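\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\conorm}{\operatorname{conorm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\lsec}{\lambda_{\mathrm{sec}}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Entropic continuity of the full Lyapunov spectrum}
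\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $C^\infty$ diffeomorphisms in any dimension, we prove that each Lyapunov
exponent is entropically continuous at every ergodic hyperbolic SRB measure,
and at every ergodic measure of maximal entropy of an entropy-dominant map.
More generally, at a hyperbolic equilibrium state, convergence of the entropy
and of the sum of the positive exponents forces convergence of all exponents
of all smooth linear cocycles. No genericity, domination, bunching or
irreducibility is assumed. Under strong positive recurrence, all singular
values satisfy exponential large deviations, and each simple exponent is
controlled by the square root of the entropy defect. Examples show that
continuity can fail at other measures, and when the map is allowed to vary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

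\subsection{Entropy and individual Lyapunov exponents}

Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold $M$, and let
$\cM(f)$ be its space of invariant probabilities, with the weak$^*$ topology.
A function on $\cM(f)$ is \emph{entropically continuous} at $\mu$ if it
converges to its value at $\mu$ along every sequence with $\nu_n\to\mu$ and
$h_{\nu_n}(f)\to h_\mu(f)$.

Buzzi, Crovisier and Sarig \cite{BCS} discovered that the two Lyapunov
exponents of a surface diffeomorphism have this property on ergodic measures
of positive entropy. From it they derived strong positive recurrence (SPR)
\cite{SPR}. The recent paper \cite{EC} treats arbitrary dimension; see
\cite{DL} for non-invertible maps. Let $\lsec(f)$ be the second largest of the
exponential growth rates of $\|\wedge^qDf^n\|_\infty$, $0\le q<\dim M$, and
let $S^+(\nu)$ be the integrated sum of the positive exponents of $\nu$. By
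\cite[Theorem~A]{EC}, $S^+$ is entropically continuous at every ergodic
measure of entropy greater than $\lsec(f)$. By \cite[Theorem~B]{EC}, $f$ is SPR
if it is \emph{entropy-dominant}, that is, if $\htop(f)>\lsec(f)$.

These higher-dimensional results concern a single number, the volume growth of
the unstable space. They leave open how this growth is shared among the
exponents. The question is already present for Anosov diffeomorphisms, where
$S^+$ is the integral of a continuous function but single exponents can jump.

The closest earlier work on single exponents concerns large deviations for
Gibbs measures on subshifts of finite type. Gou\"ezel and Stoyanov \cite{GS}
prove them for locally constant cocycles, and for cocycles with invariant
holonomies which have rank two or are pinching and twisting; see also
\cite{DKP,PP}. They also show that large deviations fail for general
continuous cocycles. The derivative of a diffeomorphism usually has no
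holonomies, and our base dynamics is only nonuniformly hyperbolic. We show
that smoothness can take the place of these hypotheses.

\subsection{Main results}

A \emph{smooth cocycle} is a $C^\infty$ automorphism $A$, covering $f$, of a
Euclidean vector bundle $V\to M$. The main example is $A=Df$. We write
$\chi_1(\nu,A)\ge\chi_2(\nu,A)\ge\cdots$ for the integrated Lyapunov exponents,
with multiplicity, and
\[
 S_j(\nu,A):=\chi_1(\nu,A)+\dots+\chi_j(\nu,A)=\chi_1(\nu,\wedge^jA).
\]
By subadditivity, $S_j(\cdot,A)$ and $S^+$ are upper semicontinuous. Every
ergodic hyperbolic measure is carried by a Borel homoclinic class, whose
ergodic measures are those homoclinically related to it \cite{SPR}.

\begin{definition}\label{def:eq}
An ergodic hyperbolic measure $\mu$ is a \emph{hyperbolic equilibrium state}
if, for some H\"older function $\varphi:M\to\mathbb R$ and some
$\beta\in\mathbb R$, it maximizes
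\[
 h_\nu(f)+\int\varphi\,d\nu-\beta S^+(\nu)
\]
among the ergodic measures on its Borel homoclinic class.
\end{definition}

This includes the ergodic hyperbolic measures of maximal entropy (MMEs), with
$\varphi=0$ and $\beta=0$, and the ergodic hyperbolic SRB measures, with
$\varphi=0$ and $\beta=1$.

\begin{mainthm}[From the positive sum to the full spectrum]\label{thm:A}
Let $\mu$ be a hyperbolic equilibrium state of a $C^\infty$ diffeomorphism $f$.
Let $\nu_n\in\cM(f)$ satisfy
\begin{equation}\label{eq:hyp}
 \nu_n\to\mu,\qquad h_{\nu_n}(f)\to h_\mu(f),\qquad S^+(\nu_n)\to S^+(\mu).
\end{equation}
Then $\chi_i(\nu_n,A)\to\chi_i(\mu,A)$ for every smooth cocycle $A$ and every $i$.
\end{mainthm}

The theorem assumes neither an entropy gap nor a rate of recurrence. In the
two principal cases, the last condition in \eqref{eq:hyp} follows from the
first two.

\begin{mainthm}[Entropic continuity of every exponent]\label{thm:B}
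Let $f$ be a $C^\infty$ diffeomorphism and let $\mu$ be ergodic. Assume one of
the following:
\begin{enumerate}
\item $\mu$ is a hyperbolic SRB measure;
\item $\mu$ is an equilibrium state of a H\"older potential and
 $h_\mu(f)>\lsec(f)$; for instance, $f$ is entropy-dominant and $\mu$ is an MME.
\end{enumerate}
Then every Lyapunov exponent of $Df$, and of any other smooth cocycle, is
entropically continuous at $\mu$.
\end{mainthm}

An SPR Borel homoclinic class $X$ carries a unique measure $\mu$ maximizing
the entropy of $f|_X$. By \cite[Theorem~D]{SPR}, which builds on
\cite{Kad,RS}, the quantity $\sqrt{h_\mu(f)-h_\nu(f)}$ controls the variation of
$S^+$ and of integrals of H\"older functions, for measures $\nu$ on $X$. Hence
Theorem~\ref{thm:A} applies to every sequence on $X$ whose entropy tends to
$h_\mu(f)$. The next result makes this quantitative. Let $s_1\ge s_2\ge\cdots$
denote singular values.

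\begin{mainthm}[Effective continuity]\label{thm:C}
Let $X$ be an SPR Borel homoclinic class of positive entropy of a $C^\infty$
diffeomorphism $f$, let $\mu$ be its MME, and let $A$ be a smooth cocycle.
\begin{enumerate}
\item For every $\delta>0$ there are $C,c>0$ such that, for all $i$ and $n$,
\[
 \mu\bigl\{x:\ |\log s_i(A^n(x))-n\chi_i(\mu,A)|>\delta n\bigr\}\le Ce^{-cn}.
\]
\item If $\chi_j(\mu,A)>\chi_{j+1}(\mu,A)$, there is $C$ such that every
invariant probability $\nu$ on $X$ satisfies
\[
 |S_j(\nu,A)-S_j(\mu,A)|\le C\sqrt{h_\mu(f)-h_\nu(f)}.
\]
The same bound holds for $|\chi_i(\nu,A)-\chi_i(\mu,A)|$ whenever
$\chi_i(\mu,A)$ is simple.
\end{enumerate}
\end{mainthm}

For an exponent of higher multiplicity we thus obtain the rate for the sum of
its copies. For each copy separately we prove continuity, but no rate.

\subsection{Sharpness of the hypotheses}

The condition on $S^+$ cannot be omitted from Theorem~\ref{thm:A}: in
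\cite[Section~1.3]{EC}, hyperbolic ergodic MMEs converge to another such
measure while $S^+$ jumps. The square root in Theorem~\ref{thm:C} is optimal.
Indeed, take an Anosov surface diffeomorphism for which $\log\|Df|_{E^u}\|$ is
not cohomologous to a constant. The equilibrium state of $t\log\|Df|_{E^u}\|$
has entropy defect of order $t^2$, and its exponent moves by order $t$.

The theorem of \cite{EC} on $S^+$ allows any ergodic limit of large entropy,
and it allows the map to vary. Neither is possible for single exponents.

\begin{proposition}[Two discontinuities]\label{prop:example}
There are entropy-dominant Anosov diffeomorphisms $f_n,f$ of $\mathbb T^4$,
with $f_n\to f$ in $C^\infty$, such that:
\begin{enumerate}
\item each $f_n$ has an ergodic measure of entropy greater than $\lsec(f_n)$ at
 which $\chi_1(\cdot,Df_n)$ is not entropically continuous;
\item there are ergodic $\nu_n\in\cM(f_n)$ converging to the MME $\mu$ of $f$, with
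\[
 h_{\nu_n}(f_n)\to\htop(f),\qquad
 \limsup_n\chi_1(\nu_n,Df_n)<\chi_1(\mu,Df).
\]
\end{enumerate}
\end{proposition}

\subsection{Examples and applications}

Theorem~\ref{thm:B}(1) applies to the volume of every ergodic nonuniformly
hyperbolic conservative diffeomorphism, however slowly it mixes.
Theorems~\ref{thm:B}(2) and~\ref{thm:C} apply to all ergodic MMEs of
entropy-dominant maps. In particular they apply in the Newhouse domains and
in the neighborhoods of products of standard maps found in
\cite[Section~1.4]{EC}. Since $\lsec=0$ on surfaces, they also cover every
smooth cocycle over every $C^\infty$ surface diffeomorphism of positive entropy.

The whole spectrum is also stable under changes of potential. Suppose that the
measure $\mu$ in Theorem~\ref{thm:B}(2) is the only equilibrium state of its
potential $\varphi$, and that continuous potentials $\varphi_n$ tend uniformly
to $\varphi$. Their equilibrium states converge to $\mu$, with converging
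entropy. Hence all their exponents converge.

\medskip
\noindent\textbf{Strategy and organization.}
It suffices to bound the top exponent from below. For independent random
matrices, Furstenberg and Kifer \cite{FK} pass to the quotient by the largest
nonrandom invariant subspace of slow vectors. Our substitute for a nonrandom
subspace is a smooth field of subspaces along a smooth disk. We choose a disk
of \emph{least} dimension that is charged by an unstable conditional measure,
or by a limit of such measures. Along it we choose a smooth slow bundle of
\emph{greatest} rank. Minimality of the dimension makes degeneration of the
iterated disk exponentially unlikely. Maximality of the rank gives uniform
growth in the quotient.

Section~\ref{sec:prelim} sets up the coding. Section~\ref{sec:regular} proves
that iterated disks have bounded geometry at most times. This is a relative of
Burguet's geometric times \cite{Bur} and of the reparametrization trees in
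\cite{BOB,EC}, but it uses no volume expansion. Section~\ref{sec:slow} makes
the two extremal choices and proves the main growth estimate.
Sections~\ref{sec:cont} and~\ref{sec:eff} deduce the theorems, and
Section~\ref{sec:ex} constructs the examples.

\section{Coding and spectral preliminaries}\label{sec:prelim}

\subsection{The induced coding}

A \emph{$(\chi,\eps)$-Pesin block} is a set $\Lambda$, along whose orbits there
is a splitting $E^s\oplus E^u$ such that, for some constant $K$,
\[
 \max\bigl\{\|Df^t|_{E^s(f^jx)}\|,\ \|Df^{-t}|_{E^u(f^jx)}\|\bigr\}
 \le Ke^{-\chi t+\eps|j|}
\]
for all $x\in\Lambda$, $j\in\mathbb Z$ and $t\ge0$. The largest block with given
constants is compact. A class $X$ is \emph{SPR} if, for some $\chi>0$ and every
$\eps>0$, some $(\chi,\eps)$-Pesin block has mass bounded below for all ergodic
measures on $X$ of nearly maximal entropy. A measure is
\emph{$\chi$-hyperbolic} if it has no exponent in $[-\chi,\chi]$.

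We use the codings of Sarig \cite{Sar} and Ben Ovadia \cite{BO}, in the
irreducible and bornological form established in \cite{SPR}.

\begin{theorem}[Coding \cite{SPR}]\label{thm:coding}
Let $X$ be a Borel homoclinic class carrying a $\chi$-hyperbolic measure. There
are an irreducible countable Markov shift $(\Sigma,\sigma)$ and a H\"older map
$\pi:\Sigma\to M$ with $\pi\sigma=f\pi$ such that:
\begin{enumerate}
\item every ergodic measure on $\Sigma$ projects to a measure on $X$ with the
 same entropy, and every $\chi$-hyperbolic ergodic measure on $X$ has an
 ergodic lift;
\item there is a bounded H\"older function $J$ on $\Sigma$ with
 $S^+(\pi_*\wh\nu)=\int J\,d\wh\nu$ for all invariant $\wh\nu$;
\item for some $\eps>0$, the preimage of each $(\chi,\eps)$-Pesin block is
 contained in a finite union of cylinders, up to a set which is null for all
 invariant measures.
\end{enumerate}
If $X$ is SPR, one can arrange that $\Sigma$ is SPR and that all ergodic
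measures on $X$ of nearly maximal entropy lift.
\end{theorem}

Fix a hyperbolic equilibrium state $\mu$. Theorem~\ref{thm:A} is immediate for
a periodic sink or source, so we assume that $\mu$ is of saddle type. Code its
class, with $\chi$ such that $\mu$ is $\chi$-hyperbolic. An ergodic lift
$\wh\mu$ is an equilibrium state of the bounded H\"older potential
$\wh\varphi=\varphi\circ\pi-\beta J$; let $\mathcal P$ be the pressure. By
\cite{BS} (see \cite{Sar11} for the two-sided setting), $\wh\mu$ is the only
equilibrium state. Moreover, for a fixed vertex $o$ and all $\xi\in\Sigma$ with
$\xi_0=\xi_n=o$, the ratio of $\wh\mu[\xi_0\dots\xi_n]$ to
$\exp(\sum_{t<n}\wh\varphi(\sigma^t\xi)-n\mathcal P)$ is bounded away from $0$
and $\infty$.

Let $\cA$ be the set of first-return loops at $o$, which we call
\emph{letters}. The \emph{length} $|w|$ of a word is the sum of the lengths of
its loops. Put $\Omega=\cA^{\mathbb N}$, with cylinders $[w]$. The \emph{return
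times} of a word or a sequence are the lengths $0=t_0<t_1<\cdots$ of its
prefixes. The measure $\wh\mu$ induces an ergodic probability $P$ of full support
on $\Omega$, with $\int|a_0|\,dP<\infty$. The Gibbs bound gives a constant
$C_0\ge1$ such that
\begin{equation}\label{eq:QB}
 C_0^{-1}P[v]\,P(Y)\le P(vY)\le C_0P[v]\,P(Y)
\end{equation}
for every word $v$ and Borel set $Y\subset\Omega$. Distinct words of the same
length have disjoint cylinders. The \emph{mass} of a set of such words is the
$P$-measure of the union of their cylinders.

Any ergodic $\wh\nu$ with $\wh\nu[o]>0$ likewise induces a probability $Q$. The
partition into letters has finite $Q$-entropy, since
$-\log P[a_0]\le C|a_0|$. Put $\nu=\pi_*\wh\nu$. The Gibbs bound, Abramov's
formula and the Shannon--McMillan--Breiman theorem give, along the prefixes $w$
of $Q$-almost every sequence,
\begin{equation}\label{eq:SMB}
 \frac1{|w|}\log\frac{Q[w]}{P[w]}\longrightarrow
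 \mathcal P-\Bigl(h_\nu(f)+\int\varphi\,d\nu-\beta S^+(\nu)\Bigr).
\end{equation}

A word $w$ is \emph{$(T,\theta)$-tight} if its letters of length greater than $T$
have total length at most $\theta|w|$. The next lemma follows ideas of
\cite{SPR}.

\begin{lemma}[Tightness]\label{lem:tight}
Let $\nu_n$ be ergodic and satisfy \eqref{eq:hyp}. For large $n$, $\nu_n$ has an
ergodic lift charging $[o]$; let $Q_n$ be the induced measure. For every
$\theta>0$ there is $T$ such that, for all large $n$, all sufficiently long
prefixes of $Q_n$-almost every sequence are $(T,\theta)$-tight.
\end{lemma}

\begin{proof}
Let $k$ be the unstable index of $\mu$, and $\chi_0>\chi$ the least modulus of its
exponents. For $j\ne k$ we have $\limsup_nS_j(\nu_n,Df)\le S^+(\mu)-\chi_0$.
Hence $\nu_n$ is eventually $\chi$-hyperbolic of index $k$. Any limit of the
lifts of $\nu_n$ to $\Gr_k(TM)$ by $E^u$ is an invariant lift of $\mu$ whose
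average logarithmic Jacobian is $S^+(\mu)$. Only the unstable lift of $\mu$ has
this property. So the unstable lifts converge. The stable lifts converge too,
by the same argument for $f^{-1}$ and continuity of $\log|\det Df|$.

Fix $\chi'\in(\chi,\chi_0)$ and a small $\eta>0$. By this convergence there is $N$
such that, for large $n$, the inequalities
\[
 \|Df^N|_{E^s}\|<e^{-\chi'N},\qquad\|Df^{-N}|_{E^u}\|<e^{-\chi'N}
\]
hold outside a set $Y$ with $\nu_n(Y)<\eta^2$. By the maximal inequality, all $x$
outside a set of $\nu_n$-measure $O(\eta)$ satisfy
$\#\{|i|\le I:f^{iN}x\in Y\}\le\eta(2I+1)$ for every $I$. For these points,
\[
 \log\|Df^t|_{E^s(f^jx)}\|\le-\chi't+C\eta(|j|+t)+CN,
\]
with $C=C(f)$, and similarly for $E^u$. Thus, for any $\eps>0$ and all small
$\eta$, a fixed compact $(\chi,\eps)$-Pesin block $\Lambda$ has
$\nu_n(\Lambda)\ge1-O(\eta)$ for large $n$.

Every limit of $\nu_n|_\Lambda$ is nonzero and dominated by $\mu|_\Lambda$. For
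small $\eps$, the local invariant manifolds of nearby points of $\Lambda$ cross
transversally. Hence $\nu_n$ is eventually homoclinically related to $\mu$, and
has an ergodic lift $\wh\nu_n$. By Theorem~\ref{thm:coding}(3) and shift
invariance, the sequence $(\wh\nu_n)$ is tight. Any limit projects to $\mu$, so it
is an equilibrium state and equals $\wh\mu$. By Kac's formula, we can choose $T$
so that $\wh\mu$ spends a proportion of time greater than $1-\theta$ in loops of
length at most $T$. The same then holds for $\wh\nu_n$ when $n$ is large. The
ergodic theorem concludes the proof.
\end{proof}

\subsection{Plaques and tubes}

Embed $M$ in a Euclidean space and use the Euclidean distance. Each past
$a^-$, made of letters, defines a map $\gamma:\Omega\to M$ by
$\gamma(a)=\pi(a^-,a)$. These maps are equicontinuous. Their closure $\Gamma$ for
pointwise convergence is therefore compact and metrizable. We call its
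elements \emph{plaques}. If $\gamma$ is a plaque and $v$ is a word, then
$\gamma_v(a):=f^{|v|}\gamma(va)$ is a plaque. Since $\pi$ is H\"older, there is
$\kappa\in(0,1]$ such that, after increasing $C_0$,
\begin{align}
 |f^t\gamma(a)-f^t\gamma(a')|&\le C_0e^{-\kappa(|w|-t)}
   &&(a,a'\in[w],\ 0\le t\le|w|),\label{eq:unstable}\\
 |f^t\gamma(a)-f^t\gamma'(a)|&\le C_0e^{-\kappa t}
   &&(\gamma,\gamma'\in\Gamma,\ t\ge0).\label{eq:stable}
\end{align}
Fix $L\ge\max\{e,\operatorname{Lip}f\}$ and define the \emph{tube}
\[
 \cT(\gamma,w):=\{x\in M:\dist(x,\gamma[w])\le L^{-|w|}\}.
\]
Then $\cT(\gamma,vw)\subset\cT(\gamma,v)$ and
$f^{|v|}\cT(\gamma,vw)\subset\cT(\gamma_v,w)$. Also
\begin{equation}\label{eq:tube}
 \diam f^t\cT(\gamma,w)\le3C_0e^{-\kappa(|w|-t)}\qquad(0\le t\le|w|).
\end{equation}

\subsection{Slow subspaces}

Fix a smooth cocycle $A$. The following is a form of Ruelle's perturbation
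theorem \cite{Rue}.

\begin{lemma}[Slow subspaces along stable sets]\label{lem:slow}
Let $Q$ be induced by an ergodic lift of $\nu$. Put $\lambda=\chi_1(\nu,A)$ and
\[
 W(x):=\bigl\{e\in V_x:\ \limsup\nolimits_t\tfrac1t\log|A^te|<\lambda\bigr\}.
\]
For $Q$-almost every $a$, the subspace $W(\gamma(a))$ is proper and depends
continuously on $\gamma\in\Gamma$. Moreover, uniformly in $\gamma$, both
$\|A^t(\gamma(a))\|$ and the conorm of the map induced by $A^t(\gamma(a))$ on
$V/W$ are $e^{\lambda t+o(t)}$.
\end{lemma}

\begin{proof}
For almost every $a$ there is a past for which $x=\pi(a^-,a)$ is Oseledets
regular with top exponent $\lambda$. Along its orbit, split $V=E\oplus W$, where
$E$ is the top Oseledets space. For small $\eps$, take Lyapunov norms with
distortion $O(e^{\eps t})$ at time $t$, in which $A$ expands $E$ by a factor
between $e^{\lambda-\eps}$ and $e^{\lambda+\eps}$, and $W$ by at most
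$e^{\lambda-5\eps}$. Identify nearby fibers by parallel transport. By
\eqref{eq:stable}, $A(f^t\gamma(a))$ differs from $A(f^tx)$ by
$O(e^{-\kappa t/2})$ in these norms, uniformly in $\gamma$.

From some time on, independent of $\gamma$, the backward graph transform is
therefore a uniform contraction on sequences of graphs of slope at most one
over $W(f^tx)$. Its fixed sequence is continuous in $\gamma$. For large $t$,
vectors in these graphs grow by at most $e^{\lambda-4\eps}$ per step, and
vectors in the quotient by a factor between $e^{\lambda-2\eps}$ and
$e^{\lambda+2\eps}$. Hence the graphs are the spaces $W(f^t\gamma(a))$. Pull back
to time zero and let $\eps\to0$.
\end{proof}

From now on $\lambda=\chi_1(\mu,A)$, and $W$ refers to this value. It is defined
at every point, and $AW(x)=W(fx)$.

\section{Regular times of smooth sheets}\label{sec:regular}

Let $p:\wh M\to M$ be a bundle of partial flags in $V$; we allow $\wh M=M$. Let
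$\wh f$ be the map induced by $A$. Embed $\wh M$ in a Euclidean space so that $p$
is a coordinate projection. For a map $\psi$ into $\wh M$ write
$\bar\psi=p\circ\psi$.

\subsection{Charts and sheets}

Let $r\ge2$ and $K\ge1$. An \emph{$(r,K)$-chart} of dimension $m$ is a continuous
map $\psi:[0,1]^m\to\wh M$ which is $C^r$ in the interior, with derivatives of
orders $1,\dots,r$ bounded by $K$. It is an \emph{$(r,K)$-sheet} if in addition
\[
 |\bar\psi(u)-\bar\psi(u')|\ge|u-u'|/K\qquad\text{for all }u,u'.
\]
A sheet is thus a field of flags along an embedded disk of $M$. A \emph{$C^r$
sheet} is an $(r,K)$-sheet for some $K$. Every sequence of $(r+1,K)$-sheets has a
subsequence converging uniformly to an $(r,K)$-sheet. Restrictions to subcubes
are always reparametrized affinely.

For a chart put
\[
 \rho(\psi,u):=\min\{\dist(u,\partial[0,1]^m),\ \conorm D\bar\psi(u)\},
\]
with $\rho=1$ if $m=0$. On the closed ball of center $u$ and radius
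$\rho(\psi,u)/(2K)$ we have
\begin{equation}\label{eq:inverse}
 |\bar\psi(u')-\bar\psi(u'')|\ge\tfrac12\rho(\psi,u)\,|u'-u''|.
\end{equation}

\begin{lemma}[Reparametrization over a tube]\label{lem:yomdin}
For every $\eps>0$ and all large $r$ there is $N_0$ with the following property.
Let $\psi$ be an $(r,1)$-chart, $\gamma$ a plaque and $|w|\ge N_0$. Then
$\bar\psi^{-1}\cT(\gamma,w)$ is covered by the images of at most $e^{\eps|w|}$
continuous maps $\omega:[0,1]^m\to[0,1]^m$ for which $\wh f^{|w|}\psi\omega$ is an
$(r,1)$-chart.
\end{lemma}

\begin{proof}
Put $n=|w|$. Yomdin's theorem \cite{Yom,Gro,Buz} gives, for large $r$, constants
$\eps_0$ and $C$ such that $Ce^{\eps n/3}$ such maps cover the preimage of any
$(n,\eps_0)$-Bowen ball of $\wh f$. It remains to cover $p^{-1}\cT(\gamma,w)$ by
$Ce^{\eps n/3}$ Bowen balls.

Use Pl\"ucker coordinates to cut each fiber into cells of diameter less than
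$\eps_0/3$, by a fixed number of hyperplanes. Their preimages under $s$
iterates form an arrangement of $O(s)$ hyperplanes, which has polynomially many
cells. Fix $s$ such that there are at most $e^{\eps s/3}$ cells. By uniform
continuity, whenever $Y\subset M$ has small enough diameter, $p^{-1}Y$ is
covered by $e^{\eps s/3}$ sets whose diameters stay below $\eps_0$ for $s$
iterates. By \eqref{eq:tube}, this applies to $Y=f^{is}\cT(\gamma,w)$ for all
$0\le i\le n/s$, with a bounded number of exceptions. Intersect the pullbacks of
these covers.
\end{proof}

\begin{lemma}[Degenerate points of a chart]\label{lem:sard}
Let $m\ge1$. There is $C=C(r,K)$ such that, for every $(r,K)$-chart $\psi$ of
dimension $m$ and every $0<s<1$, the set $\bar\psi\{\rho(\psi,\cdot)\le s\}$ lies
within distance $Cs^{1/m}$ of the images of at most $Cs^{-m/(r-1)}$
$(r,1)$-charts of dimension $m-1$ in $M$.
\end{lemma}

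\begin{proof}
We may assume that $s$ is small. For points within distance $s$ of the boundary,
restrict $\bar\psi$ to the faces of $[s,1-s]^m$ and subdivide. For the other points,
cut the cube into $O(s^{-m/(r-1)})$ cubes of side at most $s^{1/(r-1)}$. On each of
them, $\bar\psi$ is $Cs$-close in $C^1$ to its Taylor polynomial $g$ of degree
$r-1$. Let $Z$ be the image under $g$ of the part of this cube where
$\conorm Dg\le Cs$. It is a compact semialgebraic set of bounded complexity, and
its $m$-volume is at most $Cs$.

Let $Z'$ be the closure of the union of two kinds of sets: the set where $Z$ is not
a $C^1$ manifold of dimension $m$, and the relative boundaries of the sets where
a given Pl\"ucker coordinate of the tangent plane has largest modulus. Then $Z'$
is semialgebraic, of bounded complexity and of dimension less than $m$. On each
component of $Z\setminus Z'$, one coordinate projection to $\mathbb R^m$ has conorm
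at least a fixed $c>0$. If $x\in Z$ and $\dist(x,Z')>R$, then all segments of
length $cR$ issuing from the projection of $x$ lift to $Z$. Hence $R^m\le Cs$, and
$Z$ lies within $Cs^{1/m}$ of $Z'$.

By the Yomdin--Gromov algebraic lemma \cite{Gro,Bur08}, $Z'$ is the union of
boundedly many images of $(m-1)$-cubes by maps with bounded $C^r$ norm. It lies
within $Cs$ of $M$. Compose with a smooth retraction onto $M$ and subdivide.
\end{proof}

\begin{definition}\label{def:negl}
A dimension $m\ge0$ is \emph{negligible} if there is $\theta>0$ such that, for
every $T$, there are $r$ and $C,\alpha>0$ with the following property. For every
plaque $\gamma$, every $(r,1)$-chart $\psi$ of dimension $m$ in $M$ and every $n$,
the $(T,\theta)$-tight words $w$ of length $n$ with
$\cT(\gamma,w)\cap\im\psi\neq\varnothing$ have mass at most $Ce^{-\alpha n}$. The
dimension $-1$ is negligible by convention.
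\end{definition}

\subsection{Branches and their defects}

Fix $\eps,r,N_0$ as in Lemma~\ref{lem:yomdin}. For each triple $(\psi,\gamma,w)$
in that lemma, fix one nonempty family of maps $\omega$.

Let $\psi_0$ be an $(r,1)$-chart, $\gamma$ a plaque, and $w=a_0a_1\cdots$ a word with
return times $t_i$. Cut $w$ into successive blocks, ending each block as soon as
its length is at least $N_0$. At the end of a complete block which follows a
prefix $v$, apply Lemma~\ref{lem:yomdin} to this block, to $\gamma_v$ and to the
chart held at the start of the block. Choose one of the resulting maps $\omega$.
At all other return times use the identity. This gives charts
\[
 \psi_{i+1}=\wh f^{|a_i|}\circ\psi_i\circ\omega_i.
\]
We call such a sequence a \emph{branch} over $w$. All its charts are
$(r,K_1)$-charts, where $K_1$ depends only on $r$ and $N_0$. There are at most
$e^{\eps|w|}$ branches. If the choices are made uniformly at random, each branch
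has probability at least $e^{-\eps|w|}$.

If $\bar\psi_0(u_0)\in\cT(\gamma,w)$, then some branch admits points $u_i$ with
$u_i=\omega_i(u_{i+1})$. We call it a \emph{marked branch} and put
\[
 \rho_i:=\rho(\psi_i,u_i),\qquad d_i:=-\log\rho_i\in[0,\infty].
\]
A large \emph{defect} $d_i$ forces the orbit to follow a set of dimension $m-1$ for
a time proportional to $d_i$. This is the content of the next proof.

\begin{lemma}[Large defects are rare]\label{lem:defects}
Assume that $m-1$ is negligible, and let $H\ge1$ and $\delta>0$. There is
$\theta>0$ such that, for every $T$, all small $\eps$ and then all large $r$, there
are $d_*\ge T$ and $C,c>0$ with the following property. For every $\gamma$, every
$(r,1)$-chart $\psi_0$ of dimension $m$ and every $n$, the $(T,\theta)$-tight words
of length $n$ which have a marked branch with
\begin{equation}\label{eq:defects}
 \operatorname{Leb}\Bigl([0,n]\cap\bigcup_{d_i>d_*}[t_i,t_i+Hd_i]\Bigr)>\delta n
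\end{equation}
have mass at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
There is nothing to prove if $m=0$. Otherwise let $\theta_0<1$ be the tightness
constant for the dimension $m-1$. Put
\[
 b:=\frac1{2mH\log L}\le\frac12,\qquad\theta:=\frac{\theta_0b\delta}{12}.
\]
Given $T$, let $\alpha$ be the rate in Definition~\ref{def:negl}. Take
$\eps<\alpha b\delta/100$.

Let $\gamma'$ be a plaque and $\psi'$ an $(r,K_1)$-chart. Call a word $v$
\emph{singular} for $(\gamma',\psi')$ if it is $(T,\theta_0)$-tight and
$\cT(\gamma',v)$ meets one of the charts which Lemma~\ref{lem:sard} associates with
$\psi'$ and $s=L^{-2m|v|}$. For large $r$, the singular words of length $\ell$ have
mass at most
\begin{equation}\label{eq:singular}
 C_1L^{2m^2\ell/(r-1)}e^{-\alpha\ell}\le C_1e^{-\alpha\ell/2}.
\end{equation}
The constant $d_*>2T/b$ will be chosen large in terms of all the preceding ones.
We may assume that $n$ is large.

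\smallskip\noindent\emph{Step 1: singular subwords.}
Suppose that \eqref{eq:defects} holds. Consider the intervals $[t_i,t_i+\ell_i]$
with $d_i>d_*$, where $\ell_i=\min\{Hd_i,n-t_i\}$. Those with $\ell_i<d_*$ lie in
$[n-d_*,n]$. Among the others, choose disjoint ones of total length at least
$\delta n/3$. Discard those in which letters longer than $T$ occupy a proportion
greater than $\theta_0b/2$. By tightness, this removes a length at most
$2\theta n/(\theta_0b)=\delta n/6$.

In each remaining interval, let $v_i$ be the longest subword which starts at $t_i$
and has length at most $b\ell_i$. Then $|v_i|\ge b\ell_i/2$. Otherwise the next
letter would be longer than $T$ and would occupy a proportion at least $b/2$ of
the interval. It follows that $v_i$ is $(T,\theta_0)$-tight. Moreover,
\[
 \rho_i\le e^{-\ell_i/H}\le L^{-2m|v_i|}.
\]
So $\bar\psi_i(u_i)$ is within $CL^{-2|v_i|}$ of the charts of Lemma~\ref{lem:sard}.
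Put $\gamma'=\gamma_{a_0\cdots a_{i-1}}$. The same point is within
$L^{-(n-t_i)}\le L^{-2|v_i|}$ of $\gamma'[v_i]$. If $d_*$ is large, $v_i$ is
therefore singular for $(\gamma',\psi_i)$. The subwords $v_i$ are disjoint, each has
length at least $bd_*/2$, and their total length is at least $b\delta n/12$.

\smallskip\noindent\emph{Step 2: counting.}
Draw the letters according to $P$, and choose the branch at random. The pair
$(\gamma',\psi_i)$ is determined by the prefix and by the choices made up to time
$t_i$. Given these, the law of the following letters is at most $C_0P$, by
\eqref{eq:QB}. Hence, by \eqref{eq:singular}, prescribed disjoint integer
intervals of lengths $\ell'_j$ are all occupied by singular subwords with
probability at most $\prod_jC_0C_1e^{-\alpha\ell'_j/2}$. Sum over the families of
intervals allowed by Step~1, and recall that each branch has probability at least
$e^{-\eps n}$. The mass to be estimated is at most
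\[
 e^{\eps n}\,e^{-\alpha b\delta n/48}
 \Bigl(1+C_0C_1\sum_{\ell\ge bd_*/2}e^{-\alpha\ell/4}\Bigr)^n.
\]
This decays exponentially when $d_*$ is large.
\end{proof}

\subsection{Regular prefixes}

Given a sheet $\psi$, a plaque $\gamma$ and a word $v$, put
\[
 Z_v:=\wh f^{|v|}\bigl(\im\psi\cap p^{-1}\cT(\gamma,v)\bigr).
\]
The word $v$ is \emph{$(r,K)$-regular} if $Z_v$ is contained in the image of a
single $(r,K)$-sheet of the same dimension. We then fix such a sheet $\psi_v$.
Regularity depends only on $v$, and not on a branch or on later letters.

\begin{proposition}[Most times are regular]\label{prop:regular}
Assume that $m-1$ is negligible and let $\delta>0$. There is $\theta>0$ such that,
for every $T$ and all large $r$, there are $K$ and $c>0$ with the following
property. Let $\psi$ be an $(r,K_0)$-sheet of dimension $m$ and $\gamma$ a plaque.
Outside a set of mass $C(K_0)e^{-cn}$, every $(T,\theta)$-tight word $w$ of length
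$n$ whose tube meets $\im\bar\psi$ satisfies:
\begin{itemize}
\item[$(R_\delta)$] for all $t\in[0,n]$ outside a set of Lebesgue measure at most
 $\delta n$, some $(r,K)$-regular prefix of $w$ has length in $[t,t+K]$.
\end{itemize}
The constants $K$ and $c$ do not depend on $K_0$.
\end{proposition}

\begin{proof}
If $m=0$, all words are regular and $(R_\delta)$ follows from tightness. Let $m\ge1$
and $H=(4+\log L)/\kappa$. Apply Lemma~\ref{lem:defects} with $H$ and $\delta/4$,
and decrease $\theta$ so that $(2H+1)\theta\le\delta/4$. We are free to increase
$d_*$.

Subdivide $\psi$ into $\lceil K_0\rceil^m$ $(r,1)$-charts, and discard the
exceptional words for each of them. For a remaining word, take a marked branch
starting from one of these charts. Put $e_0=d_0$ and
$e_i=\max\{d_i,|a_{i-1}|\}$, and let
\[
 \mathcal S:=[0,n]\cap\bigcup_{e_i>d_*}[t_i,t_i+He_i].
\]
This set has measure at most $(\delta/4+H\theta)n$. We claim that the prefix $v$ of
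length $t_l$ is regular whenever $t_l\notin\mathcal S$ and $t_l$ is large in terms of
$K_0$.

Let $j<l$ be the last index with $t_l-t_j\ge Hd_*$. If $i\le l$ and $e_i>d_*$, then
$t_l-t_i>He_i$. This gives successively
\begin{equation}\label{eq:endpoint}
 e_{j+1}\le d_*,\qquad t_l-t_j\le(H+1)d_*,\qquad e_j\le2d_*.
\end{equation}
It also gives $t_l\ge He_0$ and
\begin{equation}\label{eq:pliss}
 t_l-t_i\ge HE_i\quad(i<j),\qquad\text{where }E_i:=\max\{e_i,e_{i+1},d_*\}.
\end{equation}
Let $U_i$ be the closed ball of center $u_i$ and radius $\rho_i/(2K_1\sqrt m)$. Take
$z\in\im\psi\cap p^{-1}\cT(\gamma,v)$. We show by induction on $i\le j$ that
$\wh f^{t_i}z=\psi_i(u_i')$ for some $u_i'\in U_i$. By \eqref{eq:tube},
\begin{equation}\label{eq:close}
 |p\wh f^{t_i}z-\bar\psi_i(u_i)|\le3C_0e^{-\kappa(t_l-t_i)}.
\end{equation}
For $i=0$ the assertion follows, because $\psi$ is a sheet,
$\rho_0\ge e^{-\kappa t_l/4}$ and $t_l$ is large. Assume it for some $i<j$. By
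\eqref{eq:inverse}, \eqref{eq:pliss} and \eqref{eq:close},
\[
 |u_i'-u_i|\le6C_0e^{-(3+\log L)E_i}.
\]
On the other hand, $\bar\psi_{i+1}=f^{|a_i|}\bar\psi_i\omega_i$. By
\eqref{eq:inverse}, the continuous map $\omega_i$ multiplies distances in $U_{i+1}$
by at least $\rho_{i+1}L^{-|a_i|}/(2K_1)$. By invariance of domain,
$\omega_i(U_{i+1})$ contains the ball of center $u_i$ and radius
\[
 \frac{\rho_{i+1}^2L^{-|a_i|}}{4K_1^2\sqrt m}
 \ge\frac{e^{-(2+\log L)E_i}}{4K_1^2\sqrt m}.
\]
If $d_*$ is large, this ball contains $u_i'$. This completes the induction.

Thus $Z_v\subset\wh f^{t_l-t_j}\psi_j(U_j)$. Restrict $\wh f^{t_l-t_j}\psi_j$ to the
cube circumscribed about $U_j$. By \eqref{eq:inverse} and \eqref{eq:endpoint}, we
obtain an $(r,K)$-sheet, with $K\ge d_*$ independent of $K_0$. The claim follows.

If $t$ is not inside a letter longer than $d_*$, there is a return time in
$[t,t+d_*]$. All components of $\mathcal S$, except possibly the last one, have
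length at least $d_*$. So the set of $t$ excluded in $(R_\delta)$ has measure at most
\[
 \theta n+2\operatorname{Leb}(\mathcal S)+C(K_0)\le\tfrac34\delta n+C(K_0).
\]
Small values of $n$ are absorbed in the constant.
\end{proof}

We shall run tests at regular times. Let $\cF_t$ be the $\sigma$-algebra on
$\Omega$ generated by the letters which begin before time $t$. Its atoms are the
cylinders of the shortest prefixes of length at least $t$. Fix integers
$G,N\ge1$ and $0<\delta<1$, and a set $Y_v\in\cF_{GN}$ for each regular word $v$.
For a sequence $a$, \emph{test $i$ takes place} if a regular prefix has length in
$[iN,(i+\delta)N]$. It \emph{fails} if $a\in vY_v$ for the shortest such prefix $v$.

\begin{lemma}[Tests]\label{lem:tests}
There is $\eta=\eta(\delta,G)>0$ such that, if $P(Y_v)\le\eta$ for all regular $v$,
then more than $\delta k$ of the first $k$ tests fail with probability at most
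$(G+1)e^{-k}$. If $\delta N\ge2K$ and a prefix of length $n\ge kN$ satisfies
$(R_{\delta^2/2})$, then at most $\delta n/N$ of these tests do not take place.
\end{lemma}

\begin{proof}
The failure of test $i$ is $\cF_{(i+G+1)N}$-measurable. By \eqref{eq:QB}, its
conditional probability given $\cF_{iN}$ is at most $C_0\eta$. If more than
$\delta k$ tests fail, then more than $\delta k/(G+1)$ fail in one residue class
modulo $G+1$. This has probability at most $(G+1)2^k(C_0\eta)^{\delta k/(G+1)}$,
which gives the first assertion. If test $i$ does not take place, the whole interval
$[iN,(i+\delta/2)N]$ is excluded in $(R_{\delta^2/2})$. This gives the second.
\end{proof}

\section{The maximal slow bundle}\label{sec:slow}

\subsection{The two extremal choices}

For a plaque $\gamma$ and a sheet $\psi$ in the Grassmann bundle $\Gr_q(V)$, put
\[
 \Omega(\gamma,\psi):=\{a:\ \bar\psi(u)=\gamma(a)\text{ and }
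 \psi(u)\subset W(\gamma(a))\text{ for some }u\}.
\]
For $q=0$ this is $\gamma^{-1}(\im\psi)$. Call the pair $(m,q)$ \emph{charged} if,
for every $r$, there are a plaque $\gamma$ and a $C^r$ sheet $\psi$ of dimension $m$
in $\Gr_q(V)$ with $P(\Omega(\gamma,\psi))>0$. The pair $(\dim M,0)$ is charged. We
fix
\[
 m:=\min\{l:(l,0)\text{ is charged}\},\qquad
 q:=\max\{l:(m,l)\text{ is charged}\}.
\]
By Lemma~\ref{lem:slow}, $q$ is less than the rank of $V$.

\begin{lemma}[Lower dimensions are negligible]\label{lem:negl}
Every dimension $l<m$ is negligible.
\end{lemma}

\begin{proof}
We argue by induction, with $\wh M=M$. Assume that $0\le l<m$ and that $l-1$ is
negligible. There is $r_1$ such that $P(\gamma^{-1}(\im\psi))=0$ for all plaques and
all $C^{r_1}$ sheets of dimension $l$.

\smallskip\noindent\emph{Step 1: sheets.}
Let $\delta=1/4$ and $G=1$. Apply Proposition~\ref{prop:regular} with $\delta^2/2$.
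It gives $\theta_1$ and, for a given $T$, numbers $r>r_1$ and $K$. Let $\psi$ be an
$(r,K_0)$-sheet. For regular $v$, let $Y_v$ be the union of the atoms $[v']$ of
$\cF_N$ for which $\cT(\gamma_v,v')$ meets $\im\psi_v$. Then
\[
 Y_v\subset\{a:\dist(\gamma_v(a),\im\psi_v)\le3C_0e^{-\kappa N}\}.
\]
The measure of the right side tends to zero as $N\to\infty$, uniformly over all
plaques and all $(r,K)$-sheets. Otherwise compactness and Fatou's lemma would give
a plaque charging a $C^{r-1}$ sheet. Fix $N$, independent of $K_0$, so large that
Lemma~\ref{lem:tests} applies.

Suppose that $|w|=n$ and that $\cT(\gamma,w)$ meets $\im\psi$. Among the first
$k=\lfloor n/N\rfloor-2$ tests, each one that takes place fails. If $w$ satisfies
$(R_{\delta^2/2})$ and $n$ is large, this gives more than $\delta k$ failures. Hence
the $(T,\theta_1)$-tight words of length $n$ whose tube meets $\im\psi$ have mass at
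most $C(K_0)e^{-c_1n}$, where $c_1>0$ does not depend on $K_0$.

\smallskip\noindent\emph{Step 2: arbitrary charts.}
We may assume $l\ge1$. Apply Lemma~\ref{lem:defects} with $H=1$ and $\delta=1/4$,
taking $\theta\le\min\{\theta_1/2,1/8\}$. For the given $T$, take $\eps<c_1/4$ and a
large smoothness $r'\ge r$. Consider an $(r',1)$-chart and a nonexceptional
$(T,\theta)$-tight word $w$ of length $n$ whose tube meets it. Any marked branch has a
return time $t_i\le n/2$ with $d_i\le d_*$. Otherwise the intervals in
\eqref{eq:defects} would cover all letters of length at most $T$ that begin in
$[0,n/2]$, hence a length greater than $n/4$.

By \eqref{eq:inverse}, $u_i$ belongs to a cube, from a fixed grid, on which $\psi_i$
is an $(r,K_0)$-sheet for a fixed $K_0$. Write $w=vw'$ with $|v|=t_i$. For each $v$,
at most $Ce^{\eps n}$ sheets arise in this way. The word $w'$ is
$(T,\theta_1)$-tight, it has length at least $n/2$, and $\cT(\gamma_v,w')$ meets one
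of these sheets. By Step~1 and \eqref{eq:QB}, the words $w$ have total mass at most
$Cne^{\eps n}e^{-c_1n/2}$.
\end{proof}

Proposition~\ref{prop:regular} is now available in dimension $m$, for every flag
bundle.

\begin{lemma}[A slow sheet of full measure]\label{lem:full}
For every $r$ there are a plaque $\gamma$ and a $C^r$ sheet $\psi$ of dimension $m$ in
$\Gr_q(V)$ with $P(\Omega(\gamma,\psi))=1$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:regular} with $\delta=1/2$. Choose $T$ so that all long
prefixes of $P$-almost every sequence are $(T,\theta)$-tight, and choose a large
smoothness $r'>r$. Take a plaque $\gamma$ and a $C^{r'}$ sheet $\psi$ with
$P(\Omega(\gamma,\psi))>0$. By the Borel--Cantelli lemma, almost every point of
$\Omega(\gamma,\psi)$ has infinitely many $(r',K)$-regular prefixes $v_j$. By the
martingale theorem, we can choose this point so that the conditional measure of
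$\Omega(\gamma,\psi)$ in $[v_j]$ tends to one. Invariance of $W$ and \eqref{eq:QB}
give
\[
 P(\Omega(\gamma_{v_j},\psi_{v_j}))\longrightarrow1.
\]
Pass to a subsequence with $\gamma_{v_j}\to\gamma_*$ and $\psi_{v_j}\to\psi_*$, where
$\psi_*$ is a $C^r$ sheet. Almost every $a$ belongs to infinitely many of the sets
$\Omega(\gamma_{v_j},\psi_{v_j})$. By the continuity in Lemma~\ref{lem:slow}, almost
every $a$ belongs to $\Omega(\gamma_*,\psi_*)$.
\end{proof}

\subsection{Growth in the quotient}

\begin{theorem}[Growth outside exponentially few words]\label{thm:growth}
For every $\delta>0$ there is $\theta>0$ such that, for every $T$, there are a
plaque $\gamma$ and $C,c>0$ with the following property. Outside a set of mass
$Ce^{-cn}$, every $(T,\theta)$-tight word $w$ of length $n$ satisfies
\[
 \log\|A^{t-s}(f^s\gamma(a))\|\ge\lambda(t-s)-\delta n
 \qquad(a\in[w],\ 0\le s\le t\le n).
\]
\end{theorem}

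\begin{proof}
Let $\wh M$ be the bundle of flags $F\subset F'$ of dimensions $q$ and $q+1$. Let
$\phi(F,F')$ be the logarithm of the norm of the map induced by $A$ on the line
$F'/F$. This function is smooth. Its Birkhoff sums $\phi_t$ satisfy
\begin{equation}\label{eq:quotient}
 e^{\phi_t(F,F')}=\frac{\dist(A^te,A^tF)}{\dist(e,F)}\le\|A^t\|
 \qquad(e\in F'\setminus F).
\end{equation}
Assume $\delta<1$ and apply Proposition~\ref{prop:regular} with $\delta^2/2$. This
gives $\theta$. Given $T$, take $r$ so large that, in addition,
$P(\Omega(\gamma',\psi'))=0$ for all plaques $\gamma'$ and all $C^{r-1}$ sheets $\psi'$
of dimension $m$ in $\Gr_{q+1}(V)$. This is possible because $q$ is maximal.

Take the plaque $\gamma$ and the sheet given by Lemma~\ref{lem:full}. Since a cube is
contractible, this sheet lifts to a $C^r$ sheet $\psi$ in $\wh M$. Since $P$ has full
support, $\gamma(\Omega)\subset\im\bar\psi$. Let $z(a)$ be the point of $\im\psi$ above
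$\gamma(a)$. For a regular word $v$, put $z_v(a)=\wh f^{|v|}z(va)$. This is the point of
$\im\psi_v$ above $\gamma_v(a)$. Its subspace $F$ lies in $W$ for almost every $a$.

\smallskip\noindent\emph{Step 1: uniform growth in probability.}
We claim that
\begin{equation}\label{eq:uniform}
 \sup_{v\text{ regular}}P\{a:\phi_N(z_v(a))<(\lambda-\delta)N\}\longrightarrow0
 \qquad(N\to\infty).
\end{equation}
It suffices to consider sequences $N_j\to\infty$ and $v_j$ with
$\gamma_{v_j}\to\gamma_*$ and $\psi_{v_j}\to\psi_*$. Then $z_{v_j}(a)=(F_j,F_j')$
converges to the point $(F_*,F_*')$ of the $C^{r-1}$ sheet $\psi_*$ above
$\gamma_*(a)$. By the choice of $r$, we have $F'_*\not\subset W(\gamma_*(a))$ for almost
every $a$. Put $W_j=W(\gamma_{v_j}(a))$. By Lemma~\ref{lem:slow}, for large $j$ there
are unit vectors $e_j\in F_j'$ whose distance from $W_j$ is bounded below. Since
$F_j\subset W_j$, \eqref{eq:quotient} and the same lemma give
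\[
 \phi_{N_j}(z_{v_j}(a))\ge\log\dist(A^{N_j}e_j,A^{N_j}W_j)\ge\lambda N_j-o(N_j).
\]
Dominated convergence proves \eqref{eq:uniform}.

\smallskip\noindent\emph{Step 2: repeated tests.}
Fix an integer $G$ with $\kappa G>1+\log\operatorname{Lip}\wh f$. If $a$ and $a'$ lie in
one atom of $\cF_{GN}$, then $|z_v(a)-z_v(a')|\le K^2C_0e^{-\kappa GN}$, because $\psi_v$
is a sheet. For large $N$, the function $\phi_N\circ z_v$ therefore oscillates by at
most one on each atom. Let $Y_v$ be the union of the atoms on which it takes a value
less than $(\lambda-\delta)N-1$. By \eqref{eq:uniform}, Lemma~\ref{lem:tests} applies
for some large $N$.

A word $w$ of length $n$ determines the first $\lfloor n/N\rfloor-G-1$ tests. For
tight words outside a set of exponentially small mass, at most $2\delta n/N$ of them
fail or do not take place. For every other index $i$ and every $a\in[w]$, the sum of
$\phi$ along the orbit of $z(a)$ over the times $[iN,(i+1)N)$ is at least
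\[
 (\lambda-\delta)N-1-2\delta N\|\phi\|_\infty.
\]
Add these bounds and use \eqref{eq:quotient}. For large $n$ we obtain the theorem with
$C_2\delta$ in place of $\delta$, where $C_2$ depends only on $A$.
\end{proof}

\section{Entropic continuity}\label{sec:cont}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose first that the $\nu_n$ are ergodic. Given $\delta>0$, take $\theta$ from
Theorem~\ref{thm:growth}, then $T$ from Lemma~\ref{lem:tight}, and then $\gamma,C,c$
from Theorem~\ref{thm:growth}. By \eqref{eq:hyp}, the limit in \eqref{eq:SMB} for $Q_n$
is less than $c/2$ when $n$ is large. Fix such an $n$.

For $Q_n$-almost every $a$, all long prefixes $w$ are tight and satisfy
$Q_n[w]\le e^{c|w|/2}P[w]$. The exceptional words of length $\ell$ which satisfy this
inequality have total $Q_n$-measure at most $Ce^{-c\ell/2}$. By the Borel--Cantelli
lemma, only finitely many prefixes of $a$ are exceptional. Thus
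$\log\|A^t(\gamma(a))\|\ge(\lambda-\delta)t$ at all large return times.
Lemma~\ref{lem:slow}, applied to $Q_n$, gives $\chi_1(\nu_n,A)\ge\lambda-\delta$.
Together with upper semicontinuity, this proves $\chi_1(\nu_n,A)\to\chi_1(\mu,A)$.
Apply this to all exterior powers of $A$ and take differences.

In general, let $\tau_n$ be the ergodic decomposition of $\nu_n$. Since $\mu$ is an
extreme point of $\cM(f)$, the measures $\tau_n$ converge to the Dirac mass at $\mu$.
Both $S^+$ and the entropy \cite{New} are bounded and upper semicontinuous, and their
$\tau_n$-averages converge to their values at $\mu$. Hence both converge to these values
in $\tau_n$-probability. By the ergodic case, so does each bounded function
$\chi_i(\cdot,A)$. Integration finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In case (1), we have $h_\mu(f)=S^+(\mu)$, while $h_\nu(f)\le S^+(\nu)$ for all $\nu$ by
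Ruelle's inequality. So $\mu$ is a hyperbolic equilibrium state. Convergence of entropy
gives $\liminf S^+(\nu_n)\ge S^+(\mu)$, and upper semicontinuity then gives
\eqref{eq:hyp}. In case (2), $\mu$ is hyperbolic by \cite[Section~2.4]{EC}, and
\eqref{eq:hyp} holds by \cite[Theorem~A]{EC}. In both cases apply
Theorem~\ref{thm:A}.
\end{proof}

\section{Effective continuity on SPR classes}\label{sec:eff}

Let $X$ and $\mu$ be as in Theorem~\ref{thm:C}, put $h=h_\mu(f)$, and use an SPR coding.
We need the following standard facts about SPR shifts \cite{Ruette,SPR}. The letters
are independent under $P$, with $P[a_0]=e^{-h|a_0|}$. There is $\beta_0>0$ with
$\int e^{\beta_0|a_0|}dP<\infty$. Every ergodic measure of entropy close enough to $h$
charges $[o]$.

We now regard $P$ and $Q$ as measures on $\cA^{\mathbb Z}$, and $\sigma$ shifts letters.
Put $\bar\tau=\int|a_0|\,dP$, and let $B(a)=A^{|a_0|}(\pi a)$ be the induced cocycle.

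\subsection{Large deviations}

\begin{lemma}[Good windows]\label{lem:windows}
For every small $\delta>0$ and every large integer $G$ there are $C,c>0$ and events
$\cB_k$, depending only on $a_{-Gk},\dots,a_{Gk}$, with $P(\cB_k)\le Ce^{-ck}$ and the
following property. If $a\notin\cB_k$ and $-k\le s\le t\le k$, then for all $j$
\begin{gather*}
 \Bigl|\sum_{s\le i<t}|a_i|-(t-s)\bar\tau\Bigr|\le\delta k,\\
 \bigl|\log\|\wedge^jB^{t-s}(\sigma^sa)\|-(t-s)\bar\tau S_j(\mu,A)\bigr|\le\delta k.
\end{gather*}
\end{lemma}

\begin{proof}
It suffices to treat $j=1$ and large $k$; for small $k$ let $\cB_k$ be the whole space.
By Cram\'er's bound, the first inequality holds outside an exponentially small event,
for any fixed positive constant in place of $\delta$. Likewise, given $\theta$, we can
choose $T$ so that $w=a_{-Gk}\cdots a_{Gk}$ is $(T,\theta)$-tight, with
$2Gk\le|w|\le3G\bar\tau k$, outside such an event.

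Apply Theorem~\ref{thm:growth} to $w$, with $\delta/(6G\bar\tau)$ in place of $\delta$. It
gives lower bounds along the orbit of $\gamma(a_{-Gk}a_{-Gk+1}\cdots)$. The letters
$a_{-k},\dots,a_{k-1}$ occupy at most $3\bar\tau k$ iterates. During these, by
\eqref{eq:stable}, that orbit stays within $C_0e^{-\kappa(G-1)k}$ of the orbit of
$\pi a$. If $G$ is large in terms of $A$, $\kappa$ and $\bar\tau$, the norms of
corresponding products agree up to a factor two. This proves the lower bound.

For the upper bound, choose $N$ with
$\int\log\|B^N\|\,dP<N(\bar\tau\lambda+\delta/8)$. Replace $\log\|B^N\|$ by its supremum
over centered cylinders, taken so long that this inequality persists. The new function
depends on finitely many letters and has an exponential moment. Cut the product into
blocks of $N$ letters and apply Cram\'er's bound for finitely dependent variables. The
last incomplete block is controlled by the first inequality.
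\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
The measure $\mu$ is the image of $\bar\tau^{-1}P\times(\text{counting measure})$ under
$(a,l)\mapsto x=f^l\pi a$, where $0\le l<|a_0|$. Take $k=n+2$ and $a\notin\cB_k$. Up to
$O(\delta n)$ factors at each end, $A^n(x)$ equals $B^t(a)$ for some $t\le k$ with
$t\bar\tau=n+O(\delta n)$. Hence $\log\|\wedge^jA^n(x)\|=nS_j(\mu,A)+O(\delta n)$ for all
$j$, with constants depending only on $A$. The remaining points have measure at most
$\int_{\cB_k}|a_0|\,dP\le Ce^{-ck/2}$. Take differences in $j$.
\end{proof}

\subsection{The square-root estimate}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
The sum of all exponents is the integral of $\log|\det A|$, which satisfies the bound
by \cite[Theorem~D]{SPR}. So the assertion on simple exponents follows from the one on
$S_j$. Replacing $A$ by $\wedge^jA$, we may assume that $j=1$ and
\[
 \zeta:=\bar\tau\bigl(\chi_1(\mu,A)-\chi_2(\mu,A)\bigr)>0.
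\]
By concavity of the square root, we may assume that $\nu$ is ergodic. We may also
assume that $h-h_\nu(f)$ is positive and small. Then $\nu$ lifts and induces a measure
$Q$. Constants below do not depend on $\nu$.

\smallskip\noindent\emph{Step 1: relative entropy.}
Put $\tau_Q=\int|a_0|\,dQ$ and $\Delta=\tau_Q(h-h_\nu(f))$. Since $P$ is a product
measure, Abramov's formula shows that the relative entropy of $Q$ with respect to $P$
on $k$ consecutive letters is at most $k\Delta$. For a function $g$ of these letters we
get
\begin{align}
 \int g\,dQ&\le k\Delta+\log\int e^g\,dP,\label{eq:DV}\\
 \Bigl|\int g\,d(Q-P)\Bigr|&\le2\|g\|_{L^2(P)}\sqrt{k\Delta}+\|g\|_\infty k\Delta.
 \label{eq:hellinger}
\end{align}
The first is the usual entropy inequality. For the second, let $\varrho$ be the density
on these letters. Write $\varrho-1=2(\sqrt\varrho-1)+(\sqrt\varrho-1)^2$, and use
$\int(\sqrt\varrho-1)^2dP\le\int\varrho\log\varrho\,dP$.

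Taking $g=\beta_0|a_0|$ in \eqref{eq:DV} gives
$\beta_0\tau_Q\le\tau_Q(h-h_\nu(f))+C$. Hence $\tau_Q$ is bounded and
$\Delta\le C(h-h_\nu(f))$.

\smallskip\noindent\emph{Step 2: local approximation of the expansion.}
Use Lemma~\ref{lem:windows} with $\delta$ small compared with $\zeta$, and with
$\cB_0$ the whole space. For $a\notin\cB_k$, the matrix $B^k(\sigma^{-k}a)$ has
$s_2/s_1\le e^{-(\zeta-3\delta)k}$. Let $E_k(a)$ be the image of its most expanded line.
Multiplying a matrix on the right by an invertible matrix $B'$ moves this image by an
angle whose sine is at most $\|B'\|\|B'^{-1}\|s_2/s_1$. Single letters in a good window
have condition number at most $Ce^{C\delta k}$. Therefore the numbers
\[
 \log\|B(a)|_{E_k(a)}\|-\lambda|a_0|
\]
change by at most $Ce^{-\zeta k/2}$ from $k$ to $k+1$, outside $\cB_k\cup\cB_{k+1}$. If $G$
is large, they oscillate by at most the same amount on each cylinder
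$[a_{-Gk}\cdots a_{Gk}]$ outside $\cB_k$. Define $g_k$ on each such cylinder as the value
at one of its points, and put $g_k=0$ on $\cB_k$. Then, for some $c'>0$,
\begin{equation}\label{eq:gk}
 |g_k|\le Ck,\qquad\|g_{k+1}-g_k\|_{L^2(P)}\le Ce^{-c'k}.
\end{equation}
Take $k_1=\lceil C_3\log(1/\Delta)\rceil$, with $C_3$ a large constant. Apply
\eqref{eq:hellinger} to the differences in \eqref{eq:gk} and add. We obtain
\begin{equation}\label{eq:mainterm}
 \Bigl|\int g_{k_1}\,d(Q-P)\Bigr|\le C\sqrt\Delta+Ck_1^3\Delta\le C\sqrt\Delta.
\end{equation}

\smallskip\noindent\emph{Step 3: bad windows of all sizes.}
Put $\cB=\bigcup_{k\ge k_1}\cB_k$. We claim that $Q(\cB)\le C\Delta$. Let $Y_n(a)$ be the
largest total cardinality of a disjoint family of integer intervals
$[i-Gk,i+Gk]\subset[0,n)$ with $k\ge k_1$ and $\sigma^ia\in\cB_k$. Put $c_1=c/(6G)$.
Disjoint windows are independent under $P$, so for large $C_3$
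\[
 \int e^{c_1Y_n}dP\le\Bigl(1+\sum_{k\ge k_1}Ce^{-ck}e^{c_1(2Gk+1)}\Bigr)^n\le e^{n\Delta}.
\]
By \eqref{eq:DV}, $\int Y_n\,dQ\le2n\Delta/c_1$. A finite family of intervals has a disjoint
subfamily covering half of its union. Hence, for every $k_2$,
\[
 (n-2Gk_2)\,Q\Bigl(\bigcup_{k_1\le k\le k_2}\cB_k\Bigr)\le2\int Y_n\,dQ.
\]
Letting $n\to\infty$ and then $k_2\to\infty$ proves the claim. Also, \eqref{eq:DV} applied
to $\frac12\beta_0|a_0|\mathbf 1_{|a_0|>k_1}$ gives
$\int_{|a_0|>k_1}|a_0|\,dQ\le C\Delta$.

\smallskip\noindent\emph{Step 4: conclusion.}
Since $Q(\cB)<1$ and $Q$ is ergodic, the top exponent of $B$ for $Q$ is simple. Let $E$
be the top Oseledets line. Almost everywhere it is the limit of the images of the most
expanded lines of $B^k(\sigma^{-k}a)$, both for $Q$ and for $P$. Put
$g=\log\|B|_E\|-\lambda|a_0|$. Then
\[
 \int g\,dQ=\tau_Q(\chi_1(\nu,A)-\lambda),\qquad\int g\,dP=0,\qquad|g|\le C|a_0|.
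\]
Outside $\cB$ we have $|g-g_{k_1}|\le Ce^{-\zeta k_1/2}\le C\Delta$. By Step~3,
$\int|g-g_{k_1}|\,dQ\le Ck_1\Delta$. The same bound holds for $P$. With
\eqref{eq:mainterm} and $\tau_Q\ge1$, this gives
$|\chi_1(\nu,A)-\lambda|\le C\sqrt\Delta$.
\end{proof}

\section{Examples}\label{sec:ex}

The construction inserts rare passages which send the fast direction to the slow one.
For random matrix products this mechanism goes back to Kifer \cite{Kif}. Producing it by
small shears is an idea of Bocker-Neto and Viana \cite{BV}.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
\emph{The unperturbed map.}
Let $g_0$ be the cat map, with eigenvalue $\alpha>1$ and unstable vector $e$. Choose a
smooth $C^1$-small perturbation $g$ such that $g-g_0$ is everywhere a multiple of $e$, and
such that $g$ is linear near $0$ with unstable multiplier $\beta\in(1,\alpha)$. Then
$Dg\,e=ue$ for a smooth function $u>1$. Put $f=g\times g_0$. The map $g_0\times g_0$ has
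entropy $2\log\alpha$ and $\lsec=\log\alpha$. Hence $f$ and all $C^1$-nearby maps are
entropy-dominant and Anosov.

The unstable plane $E$ of $f$ is constant, and $Df|_E=\operatorname{diag}(u,\alpha)$. The
MME $\mu$ of $f$ satisfies
\[
 \chi_1(\mu,Df)=\int\log u\,d\mu>\log\alpha.
\]
Indeed, Ruelle's inequality for $g$ gives the weak inequality. Equality would make the
MME of $g$ its SRB measure. Then $\log u$ would be cohomologous to $\log\alpha$,
contradicting $\beta\neq\alpha$.

Choose a mixing horseshoe $\Lambda\ni0$ with entropy close to $\htop(f)$. Its MME
$\mu_\Lambda$ is close to $\mu$, so $\chi_\Lambda:=\int\log u\,d\mu_\Lambda>\log\alpha$.

\smallskip\noindent\emph{The shears.}
Take two distinct homoclinic orbits of $0$ outside $\Lambda$. Choose $z^s$ on the first
and $z^u$ on the second, so that the forward orbit of $z^s$ and the backward orbit of
$z^u$ lie in the open neighborhood where $f$ is linear. Surround these two points by
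disjoint closed balls which miss $\Lambda$ and the rest of both orbits.

For a large integer $l$, put $\eps=(\beta/\alpha)^{l/2}$. Let $\Phi_l$ be a
diffeomorphism supported in the two balls, which moves points parallel to $E$ and whose
derivative on $E$ is
\[
 \begin{pmatrix}1&0\\ \eps&1\end{pmatrix}\text{ near }z^s,\qquad
 \begin{pmatrix}1&-\eps\\0&1\end{pmatrix}\text{ near }z^u.
\]
We use cutoff functions independent of $l$. Then $\tilde f=f\circ\Phi_l$ tends to $f$ in
$C^\infty$ as $l\to\infty$. It agrees with $f$ near $\Lambda$, and its unstable plane is
$E$. The matrix
\[
 \Pi=\begin{pmatrix}1&-\eps\\0&1\end{pmatrix}
 \begin{pmatrix}\beta^l&0\\0&\alpha^l\end{pmatrix}
 \begin{pmatrix}1&0\\ \eps&1\end{pmatrix}
\]
has upper left entry $\beta^l-\eps^2\alpha^l=0$.

\smallskip\noindent\emph{The measures.}
Define a \emph{passage} as follows. It follows the first homoclinic orbit from
$f^{-l}z^s$. About $l/2$ steps after $z^s$, it jumps to the second orbit, so as to reach
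$z^u$ exactly $l$ steps after $z^s$. It then continues to $f^lz^u$.

By specification on $\Lambda$, there are $e^{N(h_{\mu_\Lambda}(f)-o(1))}$ orbit segments
of length $N$ in $\Lambda$ which are separated at a fixed scale, begin and end within
$1/l$ of $0$, and have empirical measures tending uniformly to $\mu_\Lambda$. Alternate
passages with independent uniformly chosen segments. For large $l$, each resulting
pseudo-orbit is shadowed by a unique orbit of $\tilde f$. This orbit enters the two balls
only at the prescribed times, and near their centers.

Fix such an $l$. Averaging over the phase gives ergodic measures
$\nu_N\in\cM(\tilde f)$. Shadowing is exponentially accurate inside the segments, so
$\nu_N\to\mu_\Lambda$. Separation and upper semicontinuity give
$h_{\nu_N}(\tilde f)\to h_{\mu_\Lambda}(\tilde f)$.

Along these orbits, the derivative on $E$ alternates between $\Pi$ and diagonal matrices
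with entries $e^{N\chi_\Lambda+o(N)}$ and $\alpha^{N+o(N)}$. For two such matrices $D$ and
$D'$, the zero entry of $\Pi$ gives
$\|D\Pi D'\|\le e^{N(\chi_\Lambda+\log\alpha)+o(N)}$. Therefore
\[
 \limsup_N\chi_1(\nu_N,D\tilde f)\le\tfrac12(\chi_\Lambda+\log\alpha)
 <\chi_\Lambda=\chi_1(\mu_\Lambda,D\tilde f).
\]
This proves (1). For (2), take horseshoes $\Lambda_n$ with entropy tending to $\htop(f)$.
Then $\mu_{\Lambda_n}\to\mu$ and $\chi_{\Lambda_n}\to\chi_1(\mu,Df)$. For each $n$, choose
first $l$ and then $N$ large enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{EC} \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension},
arXiv:2611.34165 (2026).

\bibitem{BO} S. Ben Ovadia, \emph{Symbolic dynamics for non-uniformly hyperbolic
diffeomorphisms of compact smooth manifolds}, J. Mod. Dyn. 13 (2018).

\bibitem{BOB} S. Ben Ovadia and D. Burguet, \emph{Generalized u-Gibbs measures for
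$C^\infty$ diffeomorphisms}, preprint.

\bibitem{BV} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for
random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{Bur08} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma},
Israel J. Math. 168 (2008).

\bibitem{Bur} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms},
Invent. Math. 235 (2024).

\bibitem{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps},
Israel J. Math. 100 (1997).

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of
Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem{SPR} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and
exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem{BS} J. Buzzi and O. Sarig, \emph{Uniqueness of equilibrium measures for
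countable Markov shifts and multidimensional piecewise expanding maps}, Ergodic Theory
Dynam. Systems 23 (2003).

\bibitem{DL} A. Delplanque and H. Li, \emph{Strong positive recurrence for strongly
entropy expanding maps}, arXiv:2610.29814.

\bibitem{DKP} P. Duarte, S. Klein and M. Poletti, \emph{H\"older continuity of the
Lyapunov exponents of linear cocycles over hyperbolic maps}, arXiv:2110.10265.

\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on
projective spaces}, Israel J. Math. 46 (1983).

\bibitem{GS} S. Gou\"ezel and L. Stoyanov, \emph{Quantitative Pesin theory for Anosov
diffeomorphisms and flows}, arXiv:1610.05547.

\bibitem{Gro} M. Gromov, \emph{Entropy, homology and semialgebraic geometry},
Ast\'erisque 145--146 (1987).

\bibitem{Kad} S. Kadyrov, \emph{Effective uniqueness of Parry measure and exceptional
sets in ergodic theory}, Monatsh. Math. 178 (2015).

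\bibitem{Kif} Y. Kifer, \emph{Perturbations of random matrix products},
Z. Wahrsch. Verw. Gebiete 61 (1982).

\bibitem{New} S. Newhouse, \emph{Continuity properties of entropy},
Ann. of Math. 129 (1989).

\bibitem{PP} K. Park and M. Piraino, \emph{Transfer operators and limit laws for typical
cocycles}, arXiv:2007.02349.

\bibitem{Rue} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems},
Publ. Math. IH\'ES 50 (1979).

\bibitem{Ruette} S. Ruette, \emph{On the Vere-Jones classification and existence of
maximal measures for countable topological Markov chains}, Pacific J. Math. 209 (2003).

\bibitem{RS} R. R\"uhr and O. Sarig, \emph{Effective intrinsic ergodicity for countable
state Markov shifts}, Israel J. Math. 251 (2022).

\bibitem{Sar11} O. Sarig, \emph{Bernoulli equilibrium states for surface
diffeomorphisms}, J. Mod. Dyn. 5 (2011).

\bibitem{Sar} O. Sarig, \emph{Symbolic dynamics for surface diffeomorphisms with positive
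entropy}, J. Amer. Math. Soc. 26 (2013).

\bibitem{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
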